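\documentclass[10pt]{elsarticle}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\gap}{\operatorname{gap}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}{Assumption}
\newtheorem{remark}{Remark}

\begin{document}
\begin{frontmatter}

\title{Sharp decompositions of reversible diffusions into rapidly relaxing states at arbitrary temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the slow modes of a reversible diffusion can always be accounted for by the same number of rapidly relaxing states. Let $0=\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues associated with the generator of the overdamped Langevin dynamics. We prove that the Gibbs measure is a mixture of $k$ probability measures, each with spectral gap at least $c\lambda_{k+1}/\log(k+1)$. The constant $c>0$ does not depend on the potential, the temperature, the dimension or $k$. No mixture of $k$ measures does better than $\lambda_{k+1}$, and Gaussian measures show that the logarithm is necessary. When $\lambda_{k+1}/\lambda_k$ exceeds a universal constant, the logarithm disappears, and the components are close to the quasi-stationary distributions of $k$ disjoint domains. It follows that the best separation of timescales achievable by $k$ possibly overlapping states covering the configuration space is $\lambda_{k+1}/\lambda_k$, up to universal factors, whether the barriers are energetic or entropic.
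\end{abstract}
\end{frontmatter}

\section{Introduction}
\label{sec:intro}
This work concerns the overdamped Langevin dynamics
\begin{equation}
\label{eq:sde}
\d X_t=-\nabla V(X_t)\,\d t+\sqrt{2/\beta}\,\d B_t ,
\end{equation}
in a smooth potential $V$ at inverse temperature $\beta>0$, driven by a Brownian motion $(B_t)_{t\ge0}$. The process is reversible for the Gibbs probability measure $\mu\propto\e^{-\beta V}$. We write $\cL$ for its generator and $0=\lambda_1\leq\lambda_2\leq\dots$ for the eigenvalues of $-\cL$.

In molecular simulation, the long-time behavior of~\eqref{eq:sde} is commonly described through a finite list of states, inside each of which the process equilibrates quickly. Such a description with $k$ states leaves room for at most $k$ slow modes. We prove the converse, with the optimal dependence on $k$.

\paragraph{Metastable states and their timescales.}
For a domain $\Omega$, the first Dirichlet eigenvalue $\lambda_1(\Omega)$ of $-\cL$ is the exit rate from the quasi-stationary distribution (QSD), and $\lambda_2(\Omega)-\lambda_1(\Omega)$ is the rate at which the conditioned process approaches this distribution~\cite{LLLP12}. The ratio
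\begin{equation}
\label{eq:J_domain}
J(\Omega)=\frac{\lambda_2(\Omega)-\lambda_1(\Omega)}{\lambda_1(\Omega)}
\end{equation}
governs the efficiency of the Parallel Replica algorithm~\cite{V98}. Blassel, Leli\`evre and Stoltz~\cite{BLS25a} ask how states should be chosen to make it large. They answer this question as $\beta\to\infty$, for a single well of a Morse potential and for domains which are nearly flat close to the critical points. A numerical approach is developed in~\cite{BLS25b}.

In many applications the temperature is not small, the barriers are partly entropic, and both the dimension and the number of states are large. The states must also cover the configuration space, including the transition regions. In this generality, one first has to know whether good states exist, and how good they can be.

\paragraph{Decompositions of the Gibbs measure.}
We describe a family of $k$ states by membership functions $w_1,\dots,w_k\geq0$ with sum one, as is customary for Markov state models~\cite{DW05}. Equivalently, we write $\mu$ as a mixture $\sum_ip_i\mu_i$, with $p_i\mu_i=w_i\mu$. The relaxation rate of a state is the spectral gap of $\mu_i$, that is, the inverse of its Poincar\'e constant.

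Such decompositions are a standard tool. They underlie decomposition bounds for Markov chains~\cite{JSTV04}, and the proof of the Eyring--Kramers formula by Menz and Schlichting~\cite{MS14}, who construct one for Morse potentials at low temperature. In the theory of sampling, they are taken as a definition of multimodality~\cite{GLR18,KLV24}. An observation used in~\cite{GLR18,KLV24}, which is a form of Neumann bracketing, is that
\begin{equation}
\label{eq:easy}
\text{$\mu$ is a mixture of $k$ measures with spectral gap at least $\rho$}\quad\Longrightarrow\quad\lambda_{k+1}\geq\rho .
\end{equation}

\paragraph{From the spectrum to the states.}
The reconstruction of metastable states from small eigenvalues goes back to Davies~\cite{D82}. Its modern quantitative form is the higher-order Cheeger inequality of Lee, Oveis Gharan and Trevisan~\cite{LOT14}, extended to general state spaces by Miclo~\cite{M15}. The sharp version for graphs was recently proved by Li~\cite{Li26}: there are $k$ disjoint sets with conductance $O(\sqrt{\lambda_k\log(k+1)})$. These inequalities produce sets which are \emph{hard to leave}. They do not produce a covering by states which are \emph{quick to equilibrate}, as a converse of~\eqref{eq:easy} requires.

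The closest results to such a converse are due to Tanaka~\cite{T11} and to Oveis Gharan and Trevisan~\cite{OT14}. The latter show that a graph can be partitioned into at most $k$ induced subgraphs whose conductance is at least of order $\lambda_{k+1}/k^2$; see also~\cite{SZZ26} for recent algorithmic work. Through Cheeger's inequality, this gives spectral gaps of order $\lambda_{k+1}^2/k^4$. To our knowledge, no general converse of~\eqref{eq:easy} which is linear in $\lambda_{k+1}$, or which loses less than a power of $k$, was available.

\paragraph{Contributions and outline.}
Our main result, Theorem~\ref{thm:main}, states that~\eqref{eq:easy} can be reversed at the cost of a factor $C\log(k+1)$, and that this order is optimal. Theorem~\ref{thm:separation} removes the logarithm when $\lambda_{k+1}/\lambda_k$ is large. It also determines the optimal separation of timescales for a family of $k$ states up to universal factors, and relates the components to QSDs. Corollary~\ref{cor:msm} gives Markov state models reproducing all sufficiently slow timescales, with no assumption of a gap in the spectrum.

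Section~\ref{sec:setting} contains the definitions and Section~\ref{sec:results} the statements. Theorems~\ref{thm:main} and~\ref{thm:separation} are proved in Sections~\ref{sec:proof_main} and~\ref{sec:proof_separation}.

\section{Setting and notation}
\label{sec:setting}

\subsection{Notation}
The configuration space $M$ may be $\R^d$, a torus, or a more general manifold. The following is our only standing assumption.

\begin{hypothesis}
The space $M$ is a connected complete Riemannian manifold without boundary, of dimension $d\geq1$, the function $V:M\to\R$ is smooth, and
\begin{equation}
\label{hyp}
\tag{\bf H0}
\int_M\e^{-\beta V}\,\d\mathrm{vol}<+\infty .
\end{equation}
\end{hypothesis}

A constant is called \emph{universal} if it does not depend on $M$, $V$, $\beta$ or $k$. Integrals are taken with respect to $\mu$ unless another measure is indicated, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mu)$. Relations between measurable sets or functions hold up to null sets.

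\paragraph{The Dirichlet form.}
Let $H^1$ be the space of $f\in H^1_{\mathrm{loc}}(M)$ such that $f$ and $|\nabla f|$ belong to $L^2(\mu)$, and let $\cA=H^1\cap L^\infty$. We set
\[
\Gamma(f,g)=\beta^{-1}\nabla f\cdot\nabla g,\qquad \cE(f,g)=\int\Gamma(f,g),
\]
and abbreviate $\Gamma(f)=\Gamma(f,f)$ and $\cE(f)=\cE(f,f)$. The self-adjoint operator associated with $(\cE,H^1)$ is $-\cL$, and $P_t=\e^{t\cL}$ is a Markov semigroup with $P_t1=1$ (see e.g.~\cite{G09}). The numbers $\lambda_j$ are defined by the min-max formula, so that the spectrum need not be discrete.

We use the following standard facts freely. The space $\cA$ is an algebra, is stable under Lipschitz maps, and is dense in $H^1$. If $f,g\in H^1$, then $\nabla f=\nabla g$ almost everywhere on $\{f=g\}$. By Rellich's theorem, a bounded sequence in $H^1$ has a subsequence which converges weakly in $H^1$ and almost everywhere. Finally, the Leibniz rule gives
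\begin{equation}
\label{eq:leibniz}
\cE(hg)=\int h^2\Gamma(g)+\cE(h,hg^2),\qquad h,g\in\cA .
\end{equation}

\subsection{Quasi-stationary distributions}
For an open set $\Omega$, let $\lambda_j(\Omega)$ be the min-max values of $\cE$ on $H_0^1(\Omega)$, the closure of $\mathcal C_{\mathrm c}^\infty(\Omega)$ in $H^1$. If $\lambda_1(\Omega)<\lambda_2(\Omega)$, then $\lambda_1(\Omega)$ is a simple eigenvalue, with an eigenfunction $u\geq0$. By symmetry of the killed semigroup, the probability measure
\[
\nu_\Omega=\frac{u\,\mu}{\int u}
\]
is a QSD in $\Omega$, and the exit time starting from $\nu_\Omega$ is exponential with rate $\lambda_1(\Omega)$. We write $\|\nu-\nu'\|_{\mathrm{TV}}=\sup_A|\nu(A)-\nu'(A)|$.

\subsection{Decompositions and their timescales}
For a bounded measurable function $w\geq0$ with $\int w>0$, let $\gap(w)$ be the largest $\rho\geq0$ such that
\begin{equation}
\label{eq:poincare}
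\forall\,g\in\cA,\qquad \rho\,\inf_{c\in\R}\int w\,(g-c)^2\leq\int w\,\Gamma(g).
\end{equation}
This inequality extends by density to $g\in H^1$, and is unchanged if $w$ is multiplied by a positive constant. For a smooth bounded connected domain $\Omega$, the number $\gap(\1_\Omega)$ is the spectral gap of the reflected process, whereas $\gap(u^2)$ is the decorrelation rate $\lambda_2(\Omega)-\lambda_1(\Omega)$ appearing in~\eqref{eq:J_domain}.

A \emph{$k$-decomposition} is a family $w=(w_1,\dots,w_k)$ of measurable functions such that
\[
w_i\geq0,\qquad \sum_{i=1}^kw_i=1,\qquad p_i:=\int w_i>0 .
\]
Its components are the probability measures $\mu_i=w_i\mu/p_i$. Every representation of $\mu$ as a mixture of $k$ probability measures with positive weights is of this form. We define
\[
\rho(w)=\min_{1\leq i\leq k}\gap(w_i),\qquad \rho_k=\sup\left\{\rho(w):\ w\text{ is a $k$-decomposition}\right\}.
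\]

Suppose that a configuration $x$ is given the label $j$ with probability $w_j(x)$. A trajectory started from $\mu_i$ then receives the label $j$ at time $t$ with probability
\begin{equation}
\label{eq:T}
T_{ij}(t)=\int P_tw_j\,\d\mu_i .
\end{equation}
The matrix $T(t)$ is the Markov state model associated with $w$ at lag time $t$. If $\rho(w)>0$, we define the separation of timescales of $w$ as the inverse of the largest probability of changing label over one relaxation time:
\[
J(w)=\left[\max_{1\leq i\leq k}\Big(1-T_{ii}\big(1/\rho(w)\big)\Big)\right]^{-1}.
\]
This is the analog of~\eqref{eq:J_domain}, since the probability of leaving $\Omega$ within one decorrelation time, starting from $\nu_\Omega$, is $1-\e^{-1/J(\Omega)}$. We let $J_k$ be the supremum of $J(w)$ over all $k$-decompositions with $\rho(w)>0$.

\section{Statement of the main results}
\label{sec:results}

\subsection{Decomposition into rapidly relaxing states}

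\begin{theorem}
\label{thm:main}
There is a universal constant $C$ such that, under~\eqref{hyp} and for every $k\geq1$,
\begin{equation}
\label{eq:main}
\frac{\lambda_{k+1}}{C\log(k+1)}\leq\rho_k\leq\lambda_{k+1}.
\end{equation}
The logarithm is optimal: for every $k\geq4$, the standard Gaussian measure in dimension $d=\lfloor\log_4k\rfloor$ satisfies $\rho_k\leq 256\,\e\,\lambda_{k+1}/\log_4k$.
\end{theorem}

Thus $\mu$ is exactly a mixture of $k$ measures with Poincar\'e constants $O(\log(k+1)/\lambda_{k+1})$. No part of the configuration space is discarded.

\begin{remark}
Allowing polynomially many components does not remove the logarithm. In the same Gaussian example, the proof gives $\rho_\ell\leq256^A\,\e\,\lambda_{k+1}/\log_4k$ for all $\ell\leq k^A$.
\end{remark}

\subsection{The optimal separation of timescales}
Since $M$ is connected, the kernel of $\cL$ consists of the constants. Hence $\lambda_k>0$ whenever $k\geq2$ and $\lambda_{k+1}>0$.

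\begin{theorem}
\label{thm:separation}
There are universal constants $c,C,\gamma_0>0$ with the following property. Assume~\eqref{hyp}, and let $k\geq2$ be such that $\lambda_{k+1}>0$. Then
\begin{equation}
\label{eq:separation}
c\,\frac{\lambda_{k+1}}{\lambda_k}\leq J_k\leq4\,\frac{\lambda_{k+1}}{\lambda_k}.
\end{equation}
If moreover $\gamma:=\lambda_k/\lambda_{k+1}\leq\gamma_0$, then there is a $k$-decomposition $w$ with
\begin{equation}
\label{eq:no_log}
\rho(w)\geq c\,\lambda_{k+1},\qquad J(w)\geq c/\gamma,
\end{equation}
and there are disjoint connected open sets $\Omega_1,\dots,\Omega_k$ such that, for every $i$,
\begin{equation}
\label{eq:domains}
\lambda_1(\Omega_i)\leq64\lambda_k,\qquad\lambda_2(\Omega_i)\geq\lambda_{k+1},\qquad\|\mu_i-\nu_{\Omega_i}\|_{\mathrm{TV}}\leq C\sqrt\gamma .
\end{equation}
\end{theorem}

In particular, $J(\Omega_i)\geq(64\gamma)^{-1}-1$ for every $i$, however small the weight $p_i$ may be. The bound on the exit rates is optimal up to the factor $64$, since any $k$ disjoint open sets satisfy $\max_i\lambda_1(\Omega_i)\geq\lambda_k$ by the min-max formula.

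\subsection{Practical implications and limitations}

\begin{corollary}
\label{cor:msm}
There is a universal constant $C$ with the following property. Under~\eqref{hyp}, if $\lambda_{k+1}>0$, there is a $k$-decomposition such that, for every $t>0$, the eigenvalues $\theta_1(t)\geq\dots\geq\theta_k(t)$ of the Markov state model~\eqref{eq:T} satisfy
\[
\left(1-C\log(k+1)\frac{\lambda_j}{\lambda_{k+1}}\right)\e^{-t\lambda_j}\leq\theta_j(t)\leq\e^{-t\lambda_j},\qquad1\leq j\leq k .
\]
\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:main} with Lemma~\ref{lem:msm} below.
\end{proof}

\paragraph{Accuracy of Markov state models.}
The usual bounds on $\theta_j(t)$ involve the error made by projecting the eigenfunctions on the chosen states~\cite{DSS12}. Corollary~\ref{cor:msm} shows that there are always states for which the error is controlled by the spectrum alone.

\paragraph{Choice of the number of states.}
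By~\eqref{eq:separation}, a highly metastable description with $k$ states exists if and only if $\lambda_{k+1}/\lambda_k$ is large. The threshold does not deteriorate with the size of the system, and the origin of the barriers plays no role.

\paragraph{Limitations.}
Our bounds hold up to universal constants, which we have not optimized. They do not give the exact prefactors available at low temperature~\cite{BLS25a}, and the proofs are not efficient algorithms. The functions $w_i$ we construct take values in $[0,1]$. We do not know whether~\eqref{eq:main} remains true if they are required to be indicator functions.

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof_main}
The lower bound in~\eqref{eq:main} is trivial if $\lambda_{k+1}=0$. Otherwise, we multiply $\Gamma$ by a constant, which changes the unit of time, so that
\begin{equation}
\label{eq:normalization}
\lambda_{k+1}=1 .
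\end{equation}
This normalization is in force in Sections~\ref{subsec:sets}--\ref{subsec:completion}.

We look for bounded functions $h_1,\dots,h_m$, called profiles, such that each $h_i^2\mu$ has a large spectral gap, and such that the process quickly leaves the region where $\sum_ih_i^2<1$. After preliminaries in Section~\ref{subsec:sets}, we show in Section~\ref{subsec:profiles} that any set with a Dirichlet spectral gap carries a profile. Such sets are found in Section~\ref{subsec:shape} by shape optimization. In Section~\ref{subsec:completion}, a duality argument shares out the remaining mass among the profiles. The count $m\leq k$ is obtained in Section~\ref{subsec:conclusion_main}.

\subsection{Dirichlet problems on measurable sets}
\label{subsec:sets}
Working with measurable sets avoids any question of boundary regularity. For a measurable $U\subset M$, let
\[
H^1[U]=\{f\in H^1:\ f=0\text{ almost everywhere outside }U\},
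\]
which is a closed subspace of $H^1$. Let $\lambda_j[U]$ be the min-max values of $\cE$ on this space, equal to $+\infty$ if its dimension is less than $j$. Since $\lambda_j[U]\geq\lambda_j$, we have
\[
N(U):=\#\{j:\ \lambda_j[U]<1\}\leq k .
\]
The min-max values below $1$ are therefore eigenvalues. Let $e_1,\dots,e_{N(U)}$ be corresponding orthonormal eigenfunctions, let $\Pi_U$ be the orthogonal projection on their span, and define the measure
\[
\tau_U=\sum_{j=1}^{N(U)}e_j^2\,\mu ,
\]
whose total mass is $N(U)$. By the spectral theorem,
\begin{equation}
\label{eq:projection}
\|f-\Pi_Uf\|^2\leq\cE(f-\Pi_Uf)\leq\cE(f),\qquad f\in H^1[U].
\end{equation}
When $\lambda_1[U]<1$, a \emph{ground state} of $U$ is a non-negative normalized eigenfunction for $\lambda_1[U]$. One exists because $\cE(|f|)=\cE(f)$.

The second item below is a version of the spreading property of eigenfunctions used in~\cite{LOT14}.

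\begin{lemma}
\label{lem:sets}
The following properties hold.
\begin{enumerate}[(a)]
\item If $A_1,\dots,A_n$ are disjoint, then $\sum_iN(A_i)\leq k$.
\item If $K\subset U$ and $\lambda_1[K]\leq1/2$, then $\tau_U(K)\geq1/2$.
\item If $\lambda_2[K]<1$, then $K$ contains two disjoint sets $K_\pm$ with $\lambda_1[K_\pm]\leq\lambda_2[K]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The spaces $H^1[A_i]$ are orthogonal both in $L^2(\mu)$ and for $\cE$. The eigenfunctions counted by the $N(A_i)$ thus span a space on which the Rayleigh quotient is less than $1$. Its dimension is at most $k$, by~\eqref{eq:normalization}.

(b) Let $f$ be a ground state of $K$. By~\eqref{eq:projection} and the Cauchy--Schwarz inequality,
\[
\frac12\leq\|\Pi_Uf\|^2=\sum_j\langle e_j\1_K,f\rangle^2\leq\tau_U(K).
\]

(c) Let $f$ be a ground state of $K$, and let $u\perp f$ be an eigenfunction for $\lambda_2[K]$. If $u$ changes sign, we test its equation against its positive and negative parts. Both have Rayleigh quotient $\lambda_2[K]$, and we take $K_\pm=\{\pm u>0\}$. Otherwise $uf=0$, and we take the sets $\{f\neq0\}$ and $\{u\neq0\}$.
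\end{proof}

\subsection{Construction of bounded profiles}
\label{subsec:profiles}
We call \emph{profile} a function $h\in\cA$, non-negative and not identically zero, such that
\begin{equation}
\label{eq:profile}
\forall\,g\in\cA,\qquad\cE(hg)\leq\int h^2\big(\Gamma(g)+g^2\big).
\end{equation}
Its \emph{rate} is $\gap(h^2)$. A positive multiple of a profile is a profile with the same rate. A profile is \emph{saturating} if $\lambda_1[\{h\geq1\}]<1$.

Ground states are natural candidates, but we have no control on their supremum. We use instead positive solutions of a logistic equation, whose variational construction is classical~\cite{BO86}. For $0<\sigma<1$, let
\[
\eta(\sigma)=(\sigma/4)^{2/\sqrt\sigma},
\]
which is an increasing function of $\sigma$.

\begin{lemma}
\label{lem:logistic}
Let $K$ be measurable, let $\lambda=\lambda_1[K]$, and let $\sigma>0$ satisfy $\lambda+2\sigma<1$ and $\lambda_2[K]\geq\lambda+2\sigma$. Then there is a profile $h\in H^1[K]$ of rate at least $\sigma$ such that
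\[
h\leq1,\qquad\lambda_1\big[\{h>\eta(\sigma)\}\big]\leq\lambda+2\sigma .
\]
\end{lemma}
\begin{proof}
Let $f$ be a ground state of $K$, and set $\Lambda=\lambda+\sigma<1$.

\medskip\noindent{\bf Step 1: Existence.}
We minimize over $H^1[K]$ the functional
\[
I(h)=\cE(h)+\frac\Lambda2\int\left[(1-h^2)_+^2-1\right].
\]
Replacing $h$ by $\min(|h|,1)$ does not increase $I$. There is thus a minimizing sequence with values in $[0,1]$, and it is bounded in $H^1$. A weak and almost everywhere limit $h$ is a minimizer, with $0\leq h\leq1$. By dominated convergence, $t^{-2}I(tf)\to\lambda-\Lambda<0$ as $t\to0$, so that $h\neq0$. The function $t\mapsto(1-t^2)_+^2$ is $\mathcal C^1$ with bounded derivative, and the Euler--Lagrange equation reads
\begin{equation}
\label{eq:EL}
\forall\,\varphi\in H^1[K],\qquad\cE(h,\varphi)=\Lambda\int h(1-h^2)\varphi .
\end{equation}
Taking $\varphi=hg^2$ and using~\eqref{eq:leibniz}, we obtain
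\begin{equation}
\label{eq:gs}
\forall\,g\in\cA,\qquad\cE(hg)\leq\int h^2\Gamma(g)+\Lambda\|hg\|^2 .
\end{equation}
In particular, $h$ is a profile.

\medskip\noindent{\bf Step 2: The rate.}
By the spectral theorem and~\eqref{eq:gs} with $g=1$,
\[
\lambda\|h\|^2+2\sigma\left(\|h\|^2-\langle h,f\rangle^2\right)\leq\cE(h)\leq(\lambda+\sigma)\|h\|^2 .
\]
Hence $\langle h,f\rangle\geq\|h\|/\sqrt2>0$. Given $g\in\cA$, we can therefore choose $c\in\R$ such that $h(g-c)\perp f$. Then
\[
(\lambda+2\sigma)\|h(g-c)\|^2\leq\cE\big(h(g-c)\big)\leq\int h^2\Gamma(g)+(\lambda+\sigma)\|h(g-c)\|^2,
\]
which shows that $\gap(h^2)\geq\sigma$.

\medskip\noindent{\bf Step 3: The superlevel set.}
Taking $\varphi=f$ in~\eqref{eq:EL} gives $\sigma\langle h,f\rangle=\Lambda\langle h^3,f\rangle$, and so $\|h^3\|\geq\sigma\|h\|/2$. Set $\alpha=\sqrt\sigma/2$ and $\eta=\eta(\sigma)$, so that $\eta^\alpha=\sigma/4$. Let
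\[
g=(h^\alpha-\eta^\alpha)_+\in\cA,\qquad\psi=hg\in H^1[\{h>\eta\}].
\]
We have $h^{1+\alpha}\leq\psi+\eta^\alpha h$, and $\eta^\alpha\|h\|\leq\|h^3\|/2\leq\|h^{1+\alpha}\|/2$. Therefore $\|h^{1+\alpha}\|\leq2\|\psi\|$, and in particular $\psi\neq0$. Using~\eqref{eq:EL} with $\varphi=h^{1+2\alpha}$,
\[
\int h^2\Gamma(g)\leq\alpha^2\int h^{2\alpha}\Gamma(h)\leq\alpha^2\,\cE(h,h^{1+2\alpha})\leq\alpha^2\|h^{1+\alpha}\|^2\leq\sigma\|\psi\|^2 .
\]
By~\eqref{eq:gs}, it follows that $\cE(\psi)\leq(\lambda+2\sigma)\|\psi\|^2$.
\end{proof}

\subsection{A penalized shape optimization problem}
\label{subsec:shape}
We now minimize the principal eigenvalue plus a penalty which depends on the logarithm of the size of the set. Halving a minimizer must raise its eigenvalue, and this forces a spectral gap. A logarithmic accounting of this kind is familiar from recursive graph clustering~\cite{KVV04}. Here the size is measured by $\tau_U$, so that its logarithm ranges over an interval of length $O(\log(k+1))$.

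\begin{proposition}
\label{prop:selection}
Let $L_k=\log_2(4k)$ and $s_k=1/(64L_k)$. There is a universal constant $B\geq1$ with the following property. If $U\subset U^\star$ are measurable and $\lambda_1[U]\leq1/8$, then there is a profile $h\in H^1[U]$ of rate at least $s_k$ which satisfies one of the following conditions:
\begin{enumerate}[(I)]
\item $h\leq B$ and $h$ is saturating;
\item $h\leq1$ and $\displaystyle\int h^2\,\d\tau_{U^\star}\geq2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\tau=\tau_{U^\star}$ and $\Pi=\Pi_{U^\star}$. Call a set $K\subset U$ \emph{admissible} if $\lambda_1[K]\leq1/2$. For such a set, Lemma~\ref{lem:sets}(b) gives
\[
L(K):=\log_2\big(4\tau(K)\big)\in[1,L_k].
\]
We minimize $\lambda_1[K]+\Theta(L(K))$ over admissible sets, where
\[
\Theta(L)=\frac1{16}\left(\frac L{L_k}+1-\frac1{\sqrt L}\right).
\]
On $[1,L_k]$, the function $\Theta$ is increasing and concave, with values in $[0,1/8]$. Since $U$ is admissible, the infimum is at most $1/4$. The linear term of $\Theta$ will give the rate $s_k$, and the last term will give the alternative between (I) and (II).

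\medskip\noindent{\bf Step 1: Existence of a minimizer.}
Let $(K_n)$ be a minimizing sequence, with ground states $f_n$. After extraction, $\lambda_1[K_n]\to\lambda_\infty\leq1/4$, the sequence $\tau(K_n)$ converges, and $f_n\to f$ weakly in $H^1$ and almost everywhere. Since $\Pi$ has finite rank, $\Pi f_n\to\Pi f$ in $H^1$. By~\eqref{eq:projection}, $\|\Pi f\|^2\geq1/2$, so that $f\neq0$.

The quadratic form $q=\cE-\lambda_\infty\|\cdot\|^2$ satisfies $q(f_n)=q(\Pi f_n)+q(f_n-\Pi f_n)$. On $H^1[U^\star]\cap\ker\Pi$ it is continuous and non-negative, hence weakly lower semicontinuous. Thus $q(f)\leq\lim_nq(f_n)=0$, and the set $K=\{f\neq0\}\subset U$ satisfies $\lambda_1[K]\leq\lambda_\infty$. Moreover $\1_K\leq\liminf_n\1_{K_n}$, so that $\tau(K)\leq\lim_n\tau(K_n)$ by Fatou's lemma. Hence $K$ is a minimizer.

\medskip\noindent{\bf Step 2: The spectral gap of the minimizer.}
Set $\lambda=\lambda_1[K]\leq1/4$, $L=L(K)$ and $\sigma=\Theta'(L)/4$. Then
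\begin{equation}
\label{eq:sigma}
\max\left\{s_k,\frac{L^{-3/2}}{128}\right\}\leq\sigma\leq\frac1{64}.
\end{equation}
We claim that
\begin{equation}
\label{eq:half}
K'\subset K\ \text{ and }\ \lambda_1[K']\leq\lambda+2\sigma\qquad\Longrightarrow\qquad\tau(K')>\tau(K)/2 .
\end{equation}
Such a set $K'$ is admissible. If $\tau(K')\leq\tau(K)/2$, then $L(K')\leq L-1$, and concavity gives $\Theta(L(K'))\leq\Theta(L)-4\sigma$. This contradicts the minimality of $K$, and proves~\eqref{eq:half}. Two disjoint subsets of $K$ cannot both satisfy the conclusion of~\eqref{eq:half}. By Lemma~\ref{lem:sets}(c), we deduce that $\lambda_2[K]>\lambda+2\sigma$.

\medskip\noindent{\bf Step 3: The alternative.}
Lemma~\ref{lem:logistic} provides a profile $h\in H^1[K]$ with $h\leq1$ and rate at least $\sigma\geq s_k$, such that $K'=\{h>\eta(\sigma)\}$ satisfies $\lambda_1[K']\leq\lambda+2\sigma<1$. By~\eqref{eq:sigma},
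\[
\eta(\sigma)\geq\eta_L:=\exp\left(-23L^{3/4}\log\big(512L^{3/2}\big)\right).
\]
By~\eqref{eq:half},
\[
\int h^2\,\d\tau\geq\eta_L^2\,\tau(K')\geq\eta_L^2\,2^{L-3}.
\]
The right-hand side tends to infinity with $L$. Fix a universal $L_\star\geq1$ such that it is at least $2$ for all $L\geq L_\star$, and set $B=1/\eta_{L_\star}$. If $L\geq L_\star$, then $h$ satisfies (II). If $L<L_\star$, then $Bh\geq1$ on $K'$, and the profile $Bh$ satisfies (I).
\end{proof}

\subsection{From profiles to a decomposition}
\label{subsec:completion}
In this section, $h_1,\dots,h_m$ are profiles, $W=\sum_ih_i^2$, and $D$ is a constant such that $W\leq D$. We first show that functions can be cut off to the set $\{W<1\}$ at a controlled cost.

\begin{lemma}
\label{lem:cutoff}
Let $\zeta=(1-W)_+$. For every $g\in H^1$, we have $\zeta g\in H^1[\{W<1\}]$, and
\[
\|g-\zeta g\|^2\leq\int Wg^2,\qquad\cE(\zeta g)\leq(2+32D)\,\cE(g)+16\int Wg^2 .
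\]
\end{lemma}
\begin{proof}
By density, we may assume that $g\in\cA$. The first inequality follows from $(1-\zeta)^2\leq W$. Since $g\nabla h_i=\nabla(h_ig)-h_i\nabla g$, inequality~\eqref{eq:profile} gives
\[
\int g^2\Gamma(h_i)\leq2\cE(h_ig)+2\int h_i^2\Gamma(g)\leq\int h_i^2\big(4\Gamma(g)+2g^2\big).
\]
By the Cauchy--Schwarz inequality, $\Gamma(\zeta)\leq4W\1_{\{W<1\}}\sum_i\Gamma(h_i)\leq4\sum_i\Gamma(h_i)$. Hence
\[
\cE(\zeta g)\leq2\cE(g)+2\int g^2\Gamma(\zeta)\leq2\cE(g)+8\int W\big(4\Gamma(g)+2g^2\big),
\]
which implies the second inequality.
\end{proof}

The next lemma assigns the mass of $\mu$ to the profiles without any loss in the constant. It plays the role of Weinberger's effectless cut of a membrane~\cite{W63}, with convex duality in place of gradient lines.

\begin{lemma}
\label{lem:duality}
Assume that $m\geq1$ and that, for some $\kappa>0$,
\begin{equation}
\label{eq:thick}
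\forall\,g\in\cA,\qquad\kappa\|g\|^2\leq\cE(g)+\int Wg^2 .
\end{equation}
Then there are measurable functions $\omega_1,\dots,\omega_m\geq0$ with sum one such that, for every $i$,
\begin{equation}
\label{eq:hardy}
\forall\,g\in\cA,\qquad\kappa\int\omega_ig^2\leq\int\omega_i\Gamma(g)+\int h_i^2g^2 .
\end{equation}
\end{lemma}
\begin{proof}
The set $\mathcal W$ of all $\omega\in L^\infty(\mu)^m$ with non-negative entries and sum one is convex and weak-$*$ compact. For $1\leq i\leq m$ and $g\in\cA$, the map
\[
\ell_{i,g}(\omega)=\int\omega_i\big(\Gamma(g)-\kappa g^2\big)+\int h_i^2g^2
\]
is affine and weak-$*$ continuous. We need a point of $\mathcal W$ at which all these maps are non-negative. By compactness, it suffices to treat a finite family $\ell_n=\ell_{i_n,g_n}$, $1\leq n\leq r$.

Suppose that no such point exists for this family. The image of $\mathcal W$ under $(\ell_1,\dots,\ell_r)$ is then a compact convex set disjoint from $[0,\infty)^r$. By strict separation, there are $t_1,\dots,t_r\geq0$ such that
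\begin{equation}
\label{eq:separated}
\forall\,\omega\in\mathcal W,\qquad\sum_nt_n\ell_n(\omega)<0 .
\end{equation}
Define the following elements of $\cA$, empty sums being zero:
\[
G_i=\Big(\sum_{n:\,i_n=i}t_ng_n^2\Big)^{1/2},\qquad G=\min_{1\leq i\leq m}G_i .
\]
The Euclidean norm is $1$-Lipschitz, so that $\Gamma(G_i)\leq\sum_{n:\,i_n=i}t_n\Gamma(g_n)$. Choose a measurable partition $(A_i)$ of $M$ with $G=G_i$ on $A_i$. Then $\Gamma(G)=\Gamma(G_i)$ almost everywhere on $A_i$. For $\omega_i=\1_{A_i}$, we get
\[
\sum_nt_n\ell_n(\omega)\geq\sum_i\int_{A_i}\big(\Gamma(G_i)-\kappa G_i^2\big)+\sum_i\int h_i^2G_i^2\geq\cE(G)-\kappa\|G\|^2+\int WG^2 .
\]
The right-hand side is non-negative by~\eqref{eq:thick}, which contradicts~\eqref{eq:separated}.
\end{proof}

\begin{proposition}
\label{prop:completion}
Assume that each $h_i$ has rate at least $s\in(0,1]$, and that $\lambda_1[\{W<1\}]\geq1/8$. Then there is an $m$-decomposition $w$ with $\rho(w)\geq c_Ds$, where $c_D>0$ depends only on $D$.
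\end{proposition}
\begin{proof}
Since $\lambda_1[M]=0$, we have $m\geq1$. By Lemma~\ref{lem:cutoff}, for $g\in\cA$,
\[
\|g\|^2\leq2\|\zeta g\|^2+2\int Wg^2\leq16\,\cE(\zeta g)+2\int Wg^2\leq16(2+32D)\,\cE(g)+258\int Wg^2 .
\]
Thus~\eqref{eq:thick} holds with $\kappa$ depending only on $D$. Let $\omega$ be given by Lemma~\ref{lem:duality}, and set $v_i=\omega_i+h_i^2$. Given $g\in\cA$, let $c$ be its mean for the measure $h_i^2\mu$. Applying~\eqref{eq:hardy} to $g-c$,
\[
\int v_i(g-c)^2\leq\frac1\kappa\int\omega_i\Gamma(g)+\left(1+\frac1\kappa\right)\int h_i^2(g-c)^2\leq\frac{1+\kappa^{-1}}s\int v_i\Gamma(g).
\]
The functions $w_i=v_i/(1+W)$ form an $m$-decomposition, and $v_i/(1+D)\leq w_i\leq v_i$. Comparing both sides of~\eqref{eq:poincare}, as in the Holley--Stroock perturbation argument~\cite{HS87}, gives
\[
\gap(w_i)\geq\frac{s}{(1+D)(1+\kappa^{-1})}. \qedhere
\]
\end{proof}

We finally describe how profiles will be assembled. Given a sequence of profiles $h_1,\dots,h_m$, set
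\[
W_j=\sum_{i\leq j}h_i^2,\qquad U_j=\{W_j<1\},\qquad0\leq j\leq m,
\]
so that $M=U_0\supset U_1\supset\dots\supset U_m$. We call the sequence a \emph{stack} if $h_j\in H^1[U_{j-1}]$ for every $j$. The empty sequence is a stack.

\begin{lemma}
\label{lem:stack}
Let $h_1,\dots,h_m$ be a stack.
\begin{enumerate}[(a)]
\item If $h_j\leq b$ for all $j$ in a set $I$ of indices, then $\sum_{j\in I}h_j^2\leq1+b^2$.
\item If every $h_j$ is saturating, then $m+N(U_m)\leq k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) At a point $x$ where the sum is not zero, let $j$ be the largest index in $I$ with $h_j(x)\neq0$. Then $W_{j-1}(x)<1$, and the sum is at most $W_{j-1}(x)+h_j(x)^2$.

(b) The set $\{h_j\geq1\}$ is contained in $U_{j-1}\setminus U_j$. These $m$ sets are thus disjoint from each other and from $U_m$. Each satisfies $N(\{h_j\geq1\})\geq1$, and Lemma~\ref{lem:sets}(a) applies.
\end{proof}

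\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
\label{subsec:conclusion_main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\noindent{\bf Step 1: Lower bound on $\rho_k$.}
Assume~\eqref{eq:normalization}. Consider the stacks whose profiles have rate at least $s_k$ and satisfy condition (I) of Proposition~\ref{prop:selection}. By Lemma~\ref{lem:stack}(b), they have length at most $k$. Choose one of maximal length $m_1$, and set $U^\star=U_{m_1}$. Then
\begin{equation}
\label{eq:count}
m_1+N(U^\star)\leq k .
\end{equation}

We extend this stack as follows. If the current stack has length $j$ and $\lambda_1[U_j]\leq1/8$, we append the profile given by Proposition~\ref{prop:selection} for the pair $U_j\subset U^\star$. This profile belongs to $H^1[U^\star]$. It cannot satisfy (I), since it could otherwise be appended directly to $h_1,\dots,h_{m_1}$, contrary to maximality. It therefore satisfies (II). After $m_2$ such steps, Lemma~\ref{lem:stack}(a) with $b=1$ gives
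\[
2m_2\leq\int\sum_{j>m_1}h_j^2\,\d\tau_{U^\star}\leq2\,\tau_{U^\star}(M)=2N(U^\star).
\]
By~\eqref{eq:count}, the procedure stops with a stack of length $m=m_1+m_2\leq k$, for which $\lambda_1[U_m]>1/8$.

All its profiles are bounded by $B$, so that $W_m\leq1+B^2$. Proposition~\ref{prop:completion} yields an $m$-decomposition $w$ with $\rho(w)\geq cs_k$, where $c>0$ is universal. If $m<k$, we split one of the $w_i$ into $k-m+1$ equal parts, which does not change $\rho(w)$. Since $s_k^{-1}=64\log_2(4k)$, the lower bound in~\eqref{eq:main} follows.

\medskip\noindent{\bf Step 2: Upper bound on $\rho_k$.}
We recall the proof of~\eqref{eq:easy}. For any $k$-decomposition $w$, summing the Poincar\'e inequalities of the components gives
\begin{equation}
\label{eq:sum}
\forall\,g\in H^1,\qquad\rho(w)\sum_{i=1}^k\int w_i\big(g-\mu_i(g)\big)^2\leq\cE(g),
\end{equation}
where $\mu_i(g)=\int g\,\d\mu_i$. Every subspace of $H^1$ of dimension $k+1$ contains a function $g\neq0$ with $\mu_i(g)=0$ for all $i$. For this function, $\rho(w)\|g\|^2\leq\cE(g)$. Hence $\rho(w)\leq\lambda_{k+1}$.

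\medskip\noindent{\bf Step 3: Optimality.}
Let $d=\lfloor\log_4k\rfloor\geq1$, $M=\R^d$, $V(x)=|x|^2/2$ and $\beta=1$. The eigenvalues of $-\cL$ are the numbers $n_1+\dots+n_d$ with $n\in\N^d$. Exactly $\binom{2d}d\leq4^d\leq k$ of them are at most $d$, so that $\lambda_{k+1}\geq d+1>\log_4k$.

Let $w$ be an $\ell$-decomposition with $\rho=\rho(w)>0$, and choose $i$ with $p_i\geq1/\ell$. The Lebesgue density of $\mu_i$ is at most $\ell(2\pi)^{-d/2}$, so its differential entropy is at least $\frac d2\log(2\pi)-\log\ell$. By~\eqref{eq:poincare}, each coordinate has variance at most $1/\rho$ under $\mu_i$. Since Gaussian measures maximize the entropy for given variances, this entropy is at most $\frac d2\log(2\pi\e/\rho)$. Therefore $\rho_\ell\leq\e\,\ell^{2/d}$. Finally, $k<4^{d+1}\leq16^d$ gives $k^{2/d}\leq256$.
\end{proof}

\section{Proof of Theorem~\ref{thm:separation}}
\label{sec:proof_separation}
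In Section~\ref{subsec:no_log}, we use the gap between $\lambda_k$ and $\lambda_{k+1}$ to replace Proposition~\ref{prop:selection} by a statement with no logarithmic loss. Sections~\ref{subsec:msm} and~\ref{subsec:domains} show that any $k$-decomposition whose rate is much larger than $\lambda_k$ is automatically metastable. We conclude in Section~\ref{subsec:conclusion_separation}.

\subsection{Profiles in the presence of a gap}
\label{subsec:no_log}
In this section we assume~\eqref{eq:normalization}, so that $\gamma=\lambda_k$. We fix
\[
\varepsilon_0=\frac1{512},\qquad\sigma_0=\frac1{256},\qquad B_0=\frac1{\eta(\sigma_0)}.
\]

\begin{lemma}
\label{lem:gap_profile}
Let $U$ be a measurable set with $N(U)\geq1$ and $\lambda_{N(U)}[U]\leq\varepsilon_0$. Then there is a saturating profile $h\in H^1[U]$ with $h\leq B_0$ and rate at least $\sigma_0$.
\end{lemma}
\begin{proof}
Let $v$ be the infimum of $\mu(K)$ over the sets $K\subset U$ with $\lambda_1[K]\leq4\varepsilon_0$. The set $U$ is one of them. They all satisfy $\tau_U(K)\geq1/2$ by Lemma~\ref{lem:sets}(b), and $\tau_U$ has an integrable density with respect to $\mu$. Hence $v>0$. Choose such a set $K$ with $\mu(K)<4v/3$.

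We claim that $\lambda_2[K]>1/64$. Otherwise, Lemma~\ref{lem:sets}(c) gives a set $K'\subset K$ with $\mu(K')\leq\mu(K)/2$, whose ground state $f$ satisfies $\cE(f)\leq1/64$. Set
\[
g=\Pi_Uf,\qquad t=\frac1{4\sqrt{\mu(K')}} .
\]
By~\eqref{eq:projection}, $\|g-f\|\leq1/8$. By the assumption on $U$, $\cE(g)\leq\varepsilon_0$. Since $f\leq(f-t)_++t\1_{K'}$,
\[
\|(g-t)_+\|\geq\|(f-t)_+\|-\frac18\geq1-\frac14-\frac18>\frac12 .
\]
The set $K''=\{g>t\}\subset U$ thus satisfies $\lambda_1[K'']\leq4\varepsilon_0$. Outside $K'$ we have $g=g-f$, so that Chebyshev's inequality gives
\[
\mu(K'')\leq\mu(K')+\frac{\|g-f\|^2}{t^2}\leq\frac54\mu(K')\leq\frac58\mu(K)<v .
\]
This contradicts the definition of $v$, and proves the claim.

We have shown that $\lambda_1[K]+2\sigma_0\leq1/64<\lambda_2[K]$. It remains to apply Lemma~\ref{lem:logistic} with $\sigma=\sigma_0$, and to multiply the resulting profile by $B_0$.
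\end{proof}

\begin{proposition}
\label{prop:no_log}
There are universal constants $\gamma_1,c_1>0$ such that, if $\gamma\leq\gamma_1$, there is a $k$-decomposition $w$ with $\rho(w)\geq c_1$.
\end{proposition}
\begin{proof}
Choose a stack of maximal length $m$ among those whose profiles are saturating, bounded by $B_0$, and of rate at least $\sigma_0$. By Lemma~\ref{lem:stack},
\[
W:=W_m\leq D:=1+B_0^2,\qquad N(U_m)\leq k-m .
\]
Suppose that $m<k$. We may assume $\gamma<1$, so that $\lambda_1,\dots,\lambda_k$ are eigenvalues. In the span of the corresponding eigenfunctions, consider the subspace $F$ defined by the conditions $\int h_i^2g=0$ for $1\leq i\leq m$. Its dimension is at least $k-m$. For $g\in F$, the Poincar\'e inequalities of the profiles give
\[
\int Wg^2\leq\frac1{\sigma_0}\int W\Gamma(g)\leq\frac{D\gamma}{\sigma_0}\|g\|^2 .
\]
By Lemma~\ref{lem:cutoff}, there is a universal constant $C$ such that $\|g-\zeta g\|^2\leq C\gamma\|g\|^2$ and $\cE(\zeta g)\leq C\gamma\|g\|^2$ for all $g\in F$. If $\gamma_1$ is small enough, the map $g\mapsto\zeta g$ from $F$ to $H^1[U_m]$ is therefore injective, and $\lambda_{k-m}[U_m]\leq\varepsilon_0$.

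It follows that $N(U_m)=k-m$, and that $U_m$ satisfies the assumptions of Lemma~\ref{lem:gap_profile}. The stack can then be extended, which is a contradiction. Hence $m=k$ and $N(U_k)=0$, that is, $\lambda_1[U_k]\geq1$. Proposition~\ref{prop:completion} concludes the proof.
\end{proof}

\subsection{Spectrum of the transition matrix}
\label{subsec:msm}
We no longer impose~\eqref{eq:normalization}. The following estimate is in the spirit of~\cite{DSS12}.

\begin{lemma}
\label{lem:msm}
Let $w$ be a $k$-decomposition with $\rho=\rho(w)>0$. For $t>0$, the eigenvalues $\theta_1(t)\geq\dots\geq\theta_k(t)$ of $T(t)$ are non-negative, and
\begin{equation}
\label{eq:theta}
\left(1-\frac{\lambda_j}\rho\right)\e^{-t\lambda_j}\leq\theta_j(t)\leq\e^{-t\lambda_j}.
\end{equation}
Moreover, if $k\geq 2$ and $\delta=\lambda_k/\rho$, then
\begin{equation}
\label{eq:J_bounds}
\frac{1-\e^{-\delta}}2\leq\frac1{J(w)}\leq2\delta .
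\end{equation}
\end{lemma}
\begin{proof}
Equip $\R^k$ with the scalar product weighted by $(p_i)$, and define $S:L^2(\mu)\to\R^k$ by $(Sg)_i=\mu_i(g)$. Then $S^*a=\sum_ia_iw_i$, and $T(t)=SP_tS^*$ is self-adjoint and non-negative. Its eigenvalues are the $k$ largest eigenvalues of the finite-rank operator $P_{t/2}S^*SP_{t/2}$. By~\eqref{eq:sum}, for $g\in H^1$,
\[
0\leq\|g\|^2-\langle g,S^*Sg\rangle=\sum_i\int w_i\big(g-\mu_i(g)\big)^2\leq\frac{\cE(g)}\rho .
\]
The first inequality gives $P_{t/2}S^*SP_{t/2}\leq P_t$, hence the upper bound in~\eqref{eq:theta}. The lower bound is trivial if $\lambda_j\geq\rho$. Otherwise $\lambda_j<\lambda_{k+1}$, so that $\lambda_1,\dots,\lambda_j$ are eigenvalues. For $g$ in the span of the corresponding eigenfunctions, the second inequality applied to $P_{t/2}g$ gives
\[
\langle g,P_{t/2}S^*SP_{t/2}g\rangle\geq(1-\lambda_j/\rho)\,\e^{-t\lambda_j}\|g\|^2 ,
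\]
and~\eqref{eq:theta} follows.

Now take $t=1/\rho$, and let $\varepsilon=1/J(w)=1-\min_iT_{ii}(t)$. Since $T(t)$ is stochastic, Gershgorin's theorem gives $\theta_k(t)\geq1-2\varepsilon$. Each diagonal entry is a Rayleigh quotient of $T(t)$, so that $\theta_k(t)\leq1-\varepsilon$. Together with~\eqref{eq:theta}, this yields $1-2\varepsilon\leq\e^{-\delta}$ and $\varepsilon\leq1-(1-\delta)\e^{-\delta}\leq2\delta$.
\end{proof}

\subsection{Construction of the metastable domains}
\label{subsec:domains}

\begin{proposition}
\label{prop:domains}
Let $w$ be a $k$-decomposition with $\rho=\rho(w)>0$, and assume that $\delta=\lambda_k/\rho\leq10^{-3}$. Then there are disjoint connected open sets $\Omega_1,\dots,\Omega_k$ such that
\[
\lambda_1(\Omega_i)\leq64\lambda_k,\qquad\lambda_2(\Omega_i)\geq\lambda_{k+1},\qquad\|\mu_i-\nu_{\Omega_i}\|_{\mathrm{TV}}\leq23\sqrt\delta .
\]
\end{proposition}
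\begin{proof}
\noindent{\bf Step 1: The memberships are close to slow modes.}
We have $\lambda_k<\rho\leq\lambda_{k+1}$. By~\eqref{eq:sum}, the map $g\mapsto(\mu_j(g))_{1\leq j\leq k}$ is injective on the span of the first $k$ eigenfunctions, hence bijective onto $\R^k$. Let $\chi_i$ be the element of this span with $\mu_i(\chi_i)=1$ and $\mu_j(\chi_i)=0$ for $j\neq i$. By~\eqref{eq:sum} again,
\[
\|\chi_i-w_i\|^2+\int w_i(1-w_i)=\int\left[w_i(\chi_i-1)^2+(1-w_i)\chi_i^2\right]\leq\delta\|\chi_i\|^2 .
\]
Since $\|w_i\|^2\leq p_i$, this implies $\|\chi_i\|^2\leq4p_i$. Therefore
\begin{equation}
\label{eq:chi}
\|\chi_i-w_i\|^2+\int w_i(1-w_i)\leq4\delta p_i,\qquad\cE(\chi_i)\leq4\lambda_kp_i .
\end{equation}

\noindent{\bf Step 2: The domains and their eigenvalues.}
Let $r_i=\rho(\rho-\cL)^{-1}w_i$. These functions are non-negative, have sum one, satisfy $\int r_i=p_i$, and are continuous by elliptic regularity. The sets $\Omega_i=\{r_i>1/2\}$ are thus open and disjoint, with $\mu(\Omega_i)\leq2p_i$.

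The function $r_i$ minimizes $r\mapsto\cE(r)+\rho\|r-w_i\|^2$ over $H^1$. Comparing with $\chi_i$ and using~\eqref{eq:chi},
\[
\cE(r_i)+\rho\|r_i-w_i\|^2\leq8\lambda_kp_i .
\]
The function $\psi_i=(2r_i-1)_+\in H^1$ is continuous and vanishes outside $\Omega_i$. As $M$ is complete, it belongs to $H_0^1(\Omega_i)$. It satisfies $\cE(\psi_i)\leq32\lambda_kp_i$ and
\[
|\psi_i-w_i|\leq2|r_i-w_i|+\min(w_i,1-w_i).
\]
Since $\min(w_i,1-w_i)^2\leq w_i(1-w_i)$, we obtain
\begin{equation}
\label{eq:psi}
\|\psi_i-w_i\|\leq8\sqrt{\delta p_i}.
\end{equation}
By~\eqref{eq:chi}, $\|w_i\|^2\geq(1-4\delta)p_i$, and so $\|\psi_i\|^2\geq p_i/2$. Hence $\lambda_1(\Omega_i)\leq64\lambda_k<\lambda_{k+1}$ for every $i$.

If $\lambda_2(\Omega_i)<\lambda_{k+1}$ for some $i$, the disjoint sets $\Omega_1,\dots,\Omega_k$ would carry a space of dimension $k+1$ on which the Rayleigh quotient is less than $\lambda_{k+1}$. This is impossible, so that $\lambda_2(\Omega_i)\geq\lambda_{k+1}$.

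\medskip\noindent{\bf Step 3: The quasi-stationary distributions.}
Let $u_i\geq0$ be the normalized principal eigenfunction of $\Omega_i$, and set $a_i=\langle\psi_i,u_i\rangle\geq0$. By the spectral theorem,
\[
\|\psi_i-a_iu_i\|^2\leq\cE(\psi_i)/\lambda_{k+1}\leq32\delta p_i .
\]
With~\eqref{eq:psi}, this gives $\|w_i-a_iu_i\|\leq14\sqrt{\delta p_i}$. On $\Omega_i$, we use the Cauchy--Schwarz inequality. Outside $\Omega_i$, we use the identity $w_i=w_i(1-w_i)+(w_i-\psi_i)^2$. We find
\[
\int|w_i-a_iu_i|\leq14\sqrt{2\delta}\,p_i+68\,\delta p_i\leq23\sqrt\delta\,p_i .
\]
In particular $a_i>0$, and normalizing the two densities yields $\|\mu_i-\nu_{\Omega_i}\|_{\mathrm{TV}}\leq23\sqrt\delta$.

Finally, $\lambda_1(\Omega_i)$ is simple, so that $u_i$ is supported in one connected component of $\Omega_i$. Replacing $\Omega_i$ by this component preserves $\lambda_1(\Omega_i)$ and $\nu_{\Omega_i}$, and does not decrease $\lambda_2(\Omega_i)$.
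\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:separation}}
\label{subsec:conclusion_separation}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Let $\gamma=\lambda_k/\lambda_{k+1}\in(0,1]$. Every $k$-decomposition with $\rho(w)>0$ satisfies $\lambda_k/\rho(w)\geq\gamma$, by Theorem~\ref{thm:main}. By~\eqref{eq:J_bounds},
\[
\frac1{J(w)}\geq\frac{1-\e^{-\gamma}}2\geq\frac\gamma4,
\]
which is the upper bound in~\eqref{eq:separation}.

Set $\gamma_0=\min\{\gamma_1,10^{-3}c_1\}$, with the constants of Proposition~\ref{prop:no_log}. If $\gamma\leq\gamma_0$, that proposition gives a $k$-decomposition $w$ with $\rho(w)\geq c_1\lambda_{k+1}$. It satisfies $\delta=\lambda_k/\rho(w)\leq\gamma/c_1\leq10^{-3}$. Then~\eqref{eq:J_bounds} gives $J(w)\geq c_1/(2\gamma)$, which proves~\eqref{eq:no_log}, and Proposition~\ref{prop:domains} gives~\eqref{eq:domains}.

If $\gamma>\gamma_0$, Theorem~\ref{thm:main} provides a $k$-decomposition with $\rho(w)>0$, and $J(w)\geq1\geq\gamma_0/\gamma$. The lower bound in~\eqref{eq:separation} therefore holds in both cases, with $c=\min\{c_1/2,\gamma_0\}$.
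\end{proof}

\end{document}
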